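\documentclass[10pt,a4paper,twoside]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{setspace}
\usepackage[a4paper,top=33mm,bottom=27mm,left=20mm,right=20mm]{geometry}
\usepackage{hyperref}

\title{When identification becomes affordable:\\ a proof of the Erd\H os--Frankl--F\"uredi conjecture on cover-free families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
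\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle
\onehalfspace

\begin{abstract}
A family of sets is $r$-cover-free if no member lies in the union of at most $r$ others. Such families govern how small a code identifying sets of vertices can be, however the edges of the graph are modified. In 1985, Erd\H os, Frankl and F\"uredi conjectured that an $r$-cover-free family with more members than points has at least $(r+1)^2$ points.

We prove this conjecture for every $r$, in a stronger form: on fewer than $(r+1)^2$ points, the incidence vectors of the members are linearly independent. The bound is attained whenever $r+1$ is a prime power. With the same method we show that an $r$-cover-free family of size $n$ has at least $(\frac{10}{7}-o(1))\,r^2\log n/\log r$ points, as $r$ and $\log n/\log r$ tend to infinity. This improves the constant $\frac12$ obtained by D'yachkov and Rykov in 1982. It follows that the order at which $\ell$ faulty vertices can first be identified with fewer detectors than vertices is $(1+o(1))\ell^2$.
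\end{abstract}

\section{Introduction}

Suppose that we have to locate faulty vertices in a graph, and that we are allowed to change its edges beforehand. How few detectors can we hope to use? And when can we do any better than placing a private detector on each vertex?

For one fault, the relevant object is an \emph{identifying code}~\cite{KCL98}: a set $C$ of vertices whose intersections with the closed neighborhoods $N[v]$ are nonempty and pairwise distinct. Foucaud, Perarnau and Serra~\cite{FPS} showed that random edge deletions make such codes affordable. If an $n$-vertex graph has large maximum degree $\Delta$ and minimum degree $\delta\geq 66\log\Delta$, then one can delete $O(n\log\Delta)$ edges and obtain a code of size $O(n\log\Delta/\delta)$. For dense graphs this has the order of the counting bound $\lceil\log_2(n+1)\rceil$, which no modification of the graph can beat.

For several faults, the corresponding limit is itself an old open problem. Call $C$ an \emph{$\ell$-identifying code} if the sets $N[S]\cap C$ are pairwise distinct, where $S$ ranges over all sets of at most $\ell$ vertices. Frieze, Martin, Moncel, Ruszink\'o and Smyth~\cite{FMMRS07}, whose work on random graphs motivated~\cite{FPS}, showed that some graphs have such codes of size $O(\ell^2\log n)$. They also related the lower bounds to the following notion of Kautz and Singleton~\cite{KS64}.

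\begin{definition}
A family $\F$ of nonempty subsets of a finite set $X$ of \emph{points} is \emph{$r$-cover-free} if no member of $\F$ is contained in the union of at most $r$ other members.
\end{definition}

These families are also known as superimposed codes and, in group testing, as disjunct matrices.

\begin{observation}\label{obs:link}
If $\ell\geq2$ and $C$ is an $\ell$-identifying code of an $n$-vertex graph, then the sets $N[v]\cap C$ form an $(\ell-1)$-cover-free family with $n$ members on $|C|$ points.
\end{observation}

Indeed, if $v\notin S$ and $N[v]\cap C\subseteq N[S]$, then $C$ does not tell $S$ from $S\cup\{v\}$.

The $t$ singletons of a $t$-set are $r$-cover-free for every $r$; they correspond to testing each item separately. Let $T(r)$ be the least $t$ for which some $r$-cover-free family on $t$ points has more than $t$ members. The lines of an affine plane of order $r+1$, when one exists, show that $T(r)\leq (r+1)^2$.

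\begin{conjecture}[Erd\H os, Frankl and F\"uredi~\cite{EFF85}]\label{conj:EFF}
We have $T(r)=(1+o(1))r^2$. More strongly, $T(r)\geq(r+1)^2$ for every $r\geq 1$.
\end{conjecture}

Bassalygo proved that $T(r)\geq\binom{r+2}{2}$ (see~\cite{DR82}), and the bound $(\frac56+o(1))r^2$ was announced in~\cite{EFF85}. The strong form has been verified for $r\leq 5$, see~\cite{HH01,CH07}. The best general estimate that we know of is $T(r)\geq\frac{15+\sqrt{33}}{24}r^2\approx0.864\,r^2$, due to Shangguan and Ge~\cite{SG16}.

For large families, D'yachkov and Rykov~\cite{DR82} proved that an $r$-cover-free family with $n$ members needs at least
\begin{equation}\label{eq:DR}
\left(\frac12-o(1)\right)\frac{r^2\log n}{\log r}
\end{equation}
points, when $r$ is large and $n$ is large in terms of $r$. Ruszink\'o~\cite{R94} and F\"uredi~\cite{F96} gave combinatorial proofs with the constants $\frac18$ and $\frac14$. To our knowledge, the constant in~\eqref{eq:DR} has not been improved since 1982.

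\textbf{Our results and structure of the paper.} Our main result, proved in Section~\ref{sec:main}, settles Conjecture~\ref{conj:EFF}.

\begin{theorem}\label{thm:main}
Let $r\geq1$ and let $\F$ be an $r$-cover-free family on $t<(r+1)^2$ points. Then the incidence vectors of the members of $\F$ are linearly independent over $\mathbb R$. In particular, $|\F|\leq t$, and so $T(r)\geq(r+1)^2$.
\end{theorem}

In the same section we extend the argument to any number of points.

\begin{theorem}\label{thm:rate}
There is an absolute constant $K$ such that, for all $r,t\geq1$, every $r$-cover-free family $\F$ on $t$ points satisfies
$$
|\F|\leq t\,(Kr)^{1+0.7\,t/r^2}\;.
$$
\end{theorem}

This replaces $\frac12$ by $\frac{10}{7}$ in~\eqref{eq:DR}. In Section~\ref{sec:tight} we show that Theorem~\ref{thm:main} is sharp, and we describe the extremal families. In Section~\ref{sec:consequences} we return to identifying codes and watching systems. Some remarks and questions are collected at the end.

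\textbf{Our methods.} Earlier work on Conjecture~\ref{conj:EFF} counts pairs of points that lie in a single member. We use a random member instead. Suppose that a random set contains each point $x$ of a set $A$ with probability $p(x)$. Our key inequality states that $A$ can then be covered by at most
$$
\Big(\sum_{x\in A}1/p(x)\Big)^{1/2}
$$
of its possible values. A linear dependence in $\F$ supplies a member $A$, and a distribution on the other members, for which this sum is at most $t$.

We borrow several ideas. The inequality rests on a hypergraph version of Gallai's theorem on critical graphs~\cite{G63}, found in the work of Stehl\'ik~\cite{St06} and Seb\H o~\cite{Se19}. Splitting a linear dependence into two subfamilies with the same union is a device of Lindstr\"om~\cite{L72}. For Theorem~\ref{thm:rate}, we restrict to the members containing a fixed set, as in the Elias--Bassalygo bound for codes, and we count subsets lying in a single member, as in~\cite{EFF85,F96}. We then choose a cover by non-oblivious local search, in the manner of Filmus and Ward~\cite{FW12}. All the lemmas that we need are proved below.

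\section{Main theorems}\label{sec:main}

\subsection{Tools and lemmas}

Let $\B$ be a finite family of sets and let $A$ be a finite subset of their union. We write $\rho(A)$ for the least number of members of $\B$ whose union contains $A$, so that $\rho(\emptyset)=0$. A \emph{block} is a nonempty subset of a member of $\B$. Thus $\rho(A)$ is also the least number of parts in a partition of $A$ into blocks.

Two distinct points are \emph{adjacent} if together they form a block. We say that $A$ is \emph{connected} if this adjacency defines a connected graph on $A$. We say that $A$ is \emph{critical} if $\rho(A\setminus\{x\})<\rho(A)$ for every $x\in A$.

The first lemma is known~\cite{G63,St06,Se19}. We include a proof for completeness.

\begin{lemma}\label{lem:gallai}
If a nonempty set $A$ is connected and critical, then $|A|\geq2\rho(A)-1$.
\end{lemma}

\begin{proof}
Call a partition of $A$ into $\rho(A)$ blocks \emph{optimal}. We use three immediate facts.
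\begin{itemize}
\item[(a)] If $Y$ is a union of parts of an optimal partition, then it is the union of exactly $\rho(Y)$ of them.
\item[(b)] No optimal partition has parts $\{u\}$ and $\{v\}$ with $u$ adjacent to $v$.
\item[(c)] Every point of $A$ is a singleton of some optimal partition, because $A$ is critical.
\end{itemize}
Call an optimal partition \emph{best} if it has as few singletons as possible. It suffices to show that a best partition has at most one singleton.

\begin{claim}
Let $\PP$ be a best partition with $\{u\}\in\PP$, and let $v\in A$ be adjacent to $u$. Then there is a best partition whose singletons are those of $\PP$, with $\{u\}$ replaced by $\{v\}$.
\end{claim}

\begin{proof}
By (c), there is an optimal partition $\QQ$ with $\{v\}\in\QQ$. Consider the bipartite multigraph with one node for each part of $\PP$ and one node for each part of $\QQ$, in which each point $x\in A$ is an edge joining the two parts that contain $x$. Let $Y$ be the set of edges in the component of the edge $u$. It is a union of parts of $\PP$, and also a union of parts of $\QQ$. If $v\notin Y$, then by (a) the parts of $\PP$ inside $Y$ and the parts of $\QQ$ outside $Y$ form an optimal partition. It contains $\{u\}$ and $\{v\}$, contrary to (b).

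Hence there is a path from the node $\{u\}$ of $\PP$ to the node $\{v\}$ of $\QQ$. Let $x_0=u,x_1,\dots,x_{2k}=v$ be its edges, and let $P_0=\{u\},P_1,\dots,P_k$ be its nodes in $\PP$. For $1\leq i\leq k$ we have $x_{2i-1},x_{2i}\in P_i$. Also, $\{x_{2i-2},x_{2i-1}\}$ is a block, since it lies in a part of $\QQ$.

Suppose that some $P_i$ has at least three points, and take the least such $i$. Replacing $P_0,\dots,P_i$ by
$$
\{x_0,x_1\},\ \dots,\ \{x_{2i-2},x_{2i-1}\},\ P_i\setminus\{x_{2i-1}\}
$$
gives an optimal partition with fewer singletons than $\PP$, which is impossible. So $P_1,\dots,P_k$ all have two points. We obtain the required partition by replacing $P_0,\dots,P_k$ by $\{x_0,x_1\},\dots,\{x_{2k-2},x_{2k-1}\},\{v\}$.
\end{proof}

Suppose that a best partition has two singletons $\{u\}$ and $\{z\}$. By the claim, we can move the first one along a shortest path from $u$ to $z$ until it is adjacent to $z$. This contradicts (b).
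\end{proof}

\begin{definition}
Let $\mu$ be a probability distribution on a finite family of sets, let $B$ be a random set with distribution $\mu$, and put $p(x)=\Pr(x\in B)$. The \emph{harmonic cost} of a finite set $A$ is
$$
h(A,\mu)=\sum_{x\in A}\frac1{p(x)}\;,
$$
where $1/0=\infty$.
\end{definition}

We now prove the key inequality. It is an equality when $\mu$ is uniform on the singletons of $A$.

\begin{lemma}\label{lem:harmonic}
Let $\mu$ be a probability distribution with support $\B$, and let $A$ be a finite subset of the union of $\B$. Then
$$
\rho(A)^2\leq h(A,\mu)\;,
$$
and the inequality is strict if $|A|>\rho(A)$.
\end{lemma}

\begin{proof}
For $Y\subseteq A$, write $h(Y)=h(Y,\mu)$ and $m(Y)=\Pr(B\cap Y\neq\emptyset)$. We show by induction on $|Y|$ that
\begin{equation}\label{eq:ind}
\rho(Y)^2\leq m(Y)\,h(Y)\;,
\end{equation}
with strict inequality if $|Y|>\rho(Y)$. Since $m(A)\leq1$, this implies the lemma. If $|Y|\leq1$, then $|Y|=\rho(Y)$ and~\eqref{eq:ind} is an equality. Assume that $|Y|\geq2$.

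\emph{Case 1: $Y$ is not critical.} Take $x\in Y$ such that $Y'=Y\setminus\{x\}$ satisfies $\rho(Y')=\rho(Y)$. Then $\rho(Y)^2\leq m(Y')h(Y')<m(Y)h(Y)$.

\emph{Case 2: $Y$ is not connected.} Partition $Y$ into nonempty sets $Y_1,Y_2$ such that no member of $\B$ meets both. Each of $\rho$, $m$ and $h$ is additive over this partition. By induction and the Cauchy--Schwarz inequality,
$$
\rho(Y)=\rho(Y_1)+\rho(Y_2)\leq\sqrt{m(Y_1)h(Y_1)}+\sqrt{m(Y_2)h(Y_2)}\leq\sqrt{m(Y)h(Y)}\;.
$$
If $|Y|>\rho(Y)$, then $|Y_i|>\rho(Y_i)$ for some $i$, and the first inequality is strict.

\emph{Case 3: $Y$ is critical and connected.} Put $\rho=\rho(Y)$. As $Y$ is critical and $|Y|\geq2$, we have $\rho\geq2$. By Lemma~\ref{lem:gallai},
$$
\E\big(h(Y\cap B)\big)=\sum_{x\in Y}\frac{p(x)}{p(x)}=|Y|\geq2\rho-1\;.
$$
The variable $h(Y\cap B)$ is nonzero with probability $m(Y)$. Hence some $B_0\in\B$ meets $Y$ and satisfies
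$$
m(Y)\,h(Y\cap B_0)\geq2\rho-1\;.
$$
Let $Y'=Y\setminus B_0$. Then $\rho(Y')\geq\rho-1\geq1$, so $h(Y')>0$. Moreover $m(Y')<m(Y)$, because $B_0$ meets $Y$ but not $Y'$. By induction,
$$
m(Y)h(Y)>m(Y)\,h(Y\cap B_0)+m(Y')\,h(Y')\geq(2\rho-1)+(\rho-1)^2=\rho^2\;.\qedhere
$$
\end{proof}

The next lemma finds a member of small harmonic cost. We write $\one_A$ for the incidence vector of $A$.

\begin{lemma}\label{lem:dependence}
Let $\F$ be a family of nonempty subsets of a $t$-set whose incidence vectors are linearly dependent over $\mathbb R$. Then there are a member $A\in\F$ and a probability distribution $\mu$ on $\F\setminus\{A\}$ such that $h(A,\mu)\leq t$.
\end{lemma}

\begin{proof}
Separate the terms of a nontrivial linear relation according to their signs. This gives disjoint subfamilies $\PP,\NN\subseteq\F$ and positive coefficients such that
\begin{equation}\label{eq:f}
f:=\sum_{A\in\PP}a_A\one_A=\sum_{B\in\NN}b_B\one_B\;.
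\end{equation}
Both subfamilies are nonempty, since the members of $\F$ are nonempty. Put $a=\sum_{A\in\PP} a_A$ and $b=\sum_{B\in\NN} b_B$. By symmetry we may assume that $a\geq b$.

Let $\mu$ give probability $b_B/b$ to each $B\in\NN$. Then $p(x)=f(x)/b$, and therefore
\begin{equation}\label{eq:identity}
\sum_{A\in\PP}a_A\,h(A,\mu)=\sum_{x:\,f(x)>0}\frac{b}{f(x)}\sum_{A\in\PP:\ x\in A}a_A=b\,\big|\{x:f(x)>0\}\big|\leq at\;.
\end{equation}
Hence $h(A,\mu)\leq t$ for some $A\in\PP$.
\end{proof}

The last lemma is needed only for Theorem~\ref{thm:rate}. It provides a partial cover that is hard to improve.

\begin{lemma}\label{lem:local}
Let $A$ be a nonempty finite set, let $\B$ be a nonempty finite family of sets, and let $k\geq1$. There are $B_1,\dots,B_k\in\B$, not necessarily distinct, with the following property. If $M\subseteq A\setminus(B_1\cup\dots\cup B_k)$ and $\mu$ is a probability distribution on the members of $\B$ that contain $M$, then
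$$
|M|\leq\frac{25}{36}\cdot\frac{h(A,\mu)}{k^2}\;.
$$
\end{lemma}

\begin{proof}
Define a decreasing sequence by
$$
g_0=1,\quad g_1=0.6,\quad g_2=0.432,\quad g_3=0.336,\qquad g_i=\frac{5}{3(i+2)}\quad\text{for }i\geq4\;.
$$
It satisfies
\begin{equation}\label{eq:g}
i\,g_{i-1}^2\leq\tfrac53\,g_i\qquad\text{for all }i\geq1\;.
\end{equation}
For $i=1,2$ this is an equality. For $i=3$ it reads $0.559872\leq0.56$, and for $i=4$ it reads $0.451584\leq\frac{25}{54}$. For $i\geq5$ it is equivalent to $i(i+2)\leq(i+1)^2$.

Given $B_1,\dots,B_k\in\B$, let $\nu(x)$ be the number of indices $i$ with $x\in B_i$. Choose the sets so as to maximize
$$
\Phi=\sum_{x\in A}\ \sum_{i=0}^{\nu(x)-1}g_i^2\;.
$$
Put $A'=\{x\in A:\nu(x)\geq1\}$ and $Z=\sum_{x\in A'}g_{\nu(x)}$. Removing $B_i$ from the list decreases $\Phi$ by $L_i=\sum_{x\in A\cap B_i}g_{\nu(x)-1}^2$. By~\eqref{eq:g},
$$
\sum_{i=1}^kL_i=\sum_{x\in A'}\nu(x)\,g_{\nu(x)-1}^2\leq\tfrac53Z\;,
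$$
so $L_i\leq 5Z/(3k)$ for some $i$. Remove this $B_i$ and insert any $B\in\B$ in its place. Since the sequence $g$ is decreasing, the insertion increases $\Phi$ by at least $\sum_{x\in A\cap B}g_{\nu(x)}^2$. By the maximality of $\Phi$,
\begin{equation}\label{eq:swap}
\sum_{x\in A\cap B}g_{\nu(x)}^2\leq\frac{5Z}{3k}\qquad\text{for every }B\in\B\;.
\end{equation}

Now let $M$ and $\mu$ be as in the statement. We may assume that $h=h(A,\mu)$ is finite. Every $x\in M$ has $p(x)=1$ and $\nu(x)=0$. Averaging~\eqref{eq:swap} over $\mu$ and applying the Cauchy--Schwarz inequality, we get
$$
\frac{5Z}{3k}\geq|M|+\sum_{x\in A'}p(x)\,g_{\nu(x)}^2\geq|M|+\frac{Z^2}{h}\;.
$$
The maximum of $\frac{5Z}{3k}-\frac{Z^2}{h}$ over all real $Z$ is $\frac{25h}{36k^2}$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\F$ be an $r$-cover-free family on $t$ points, and suppose that its incidence vectors are linearly dependent. By Lemma~\ref{lem:dependence}, there are $A\in\F$ and a distribution $\mu$ on $\F\setminus\{A\}$ with $h(A,\mu)\leq t$. As this cost is finite, the support of $\mu$ covers $A$. By Lemma~\ref{lem:harmonic}, the set $A$ is covered by at most $\sqrt t$ other members of $\F$. Since $\F$ is $r$-cover-free, $\sqrt t\geq r+1$.
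\end{proof}

\subsection{Proof of the bound for large families}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
If $r<1000$, the result follows from $|\F|\leq2^t$ once $K$ is large enough. So assume that $r\geq1000$. By Theorem~\ref{thm:main}, we may also assume that $t>r^2$. Set
$$
j=\left\lfloor\frac{0.7\,t}{r^2}\right\rfloor+1,\qquad i=\left\lceil\frac j2\right\rceil,\qquad d=\left\lfloor\frac r{500}\right\rfloor,\qquad k=r-d,\qquad s=di\;.
$$
We have $d\geq2$, $d\geq r/1000$ and $k\geq0.998\,r$. It follows that
\begin{equation}\label{eq:parameters}
s\geq j,\qquad s\geq\frac{rj}{2000},\qquad \frac tj<2r^2,\qquad j>\frac{25\,t}{36\,k^2}\;.
\end{equation}
We shall prove that $|\F|\leq2t\,(11000\,r)^j$, which implies the theorem. The argument has three steps:
\begin{enumerate}
\item We discard the members that are determined by at most $i$ of their points.
\item We discard the members with many $j$-subsets through which the harmonic cost is large.
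\item We show that any remaining member would be covered by at most $r$ others.
\end{enumerate}

\textbf{Step 1. Members with a small private subset}

Call $A\in\F$ \emph{isolated} if some subset of $A$ with at most $i$ points lies in no other member. Different isolated members have different such subsets. By~\eqref{eq:parameters}, the number of isolated members is therefore at most
$$
\sum_{u=0}^{i}\binom tu\leq\left(\frac{et}{i}\right)^i\leq(4er^2)^{(j+1)/2}\leq(4r)^{j+1}\leq t\,(4r)^j\;.
$$

\textbf{Step 2. Members with many exceptional subsets}

Let $M$ be a $j$-subset of a member $A\in\F$. Call $M$ \emph{exceptional for $A$} if there is no probability distribution $\mu$ on $\{B\in\F\setminus\{A\}:M\subseteq B\}$ with $h(A,\mu)\leq t$.

A fixed set $M$ is exceptional for at most $t$ members. Indeed, any $t+1$ members containing $M$ have linearly dependent incidence vectors. By Lemma~\ref{lem:dependence}, $M$ is not exceptional for one of them.

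Call $A$ \emph{heavy} if at least $\binom sj$ of its $j$-subsets are exceptional for $A$. By double counting and~\eqref{eq:parameters}, the number of heavy members is at most
$$
t\binom tj\Big/\binom sj\leq t\left(\frac{et}{s}\right)^j\leq t\,(4000\,e\,r)^j\leq t\,(11000\,r)^j\;.
$$

\textbf{Step 3. Covering a remaining member}

Suppose that $|\F|>2t\,(11000\,r)^j$. Then some $A\in\F$ is neither isolated nor heavy. Apply Lemma~\ref{lem:local} to $A$, to the family $\F\setminus\{A\}$ and to $k$, and let $U=A\setminus(B_1\cup\dots\cup B_k)$.

Assume first that $|U|\geq s$. Since $A$ is not heavy, some $j$-subset $M$ of $U$ is not exceptional for $A$. Lemma~\ref{lem:local} then gives $j\leq25t/(36k^2)$, contrary to~\eqref{eq:parameters}.

Hence $|U|<s=di$, and $U$ is a union of at most $d$ sets of size at most $i$. Since $A$ is not isolated, each of these sets lies in another member of $\F$. Together with $B_1,\dots,B_k$, we have covered $A$ by at most $k+d=r$ other members. This is a contradiction.
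\end{proof}

\section{Optimality of Theorem~\ref{thm:main}}\label{sec:tight}

Throughout this section we write $q=r+1$. A family is \emph{linear} if any two members share at most one point. A linear family of $q$-sets is clearly $r$-cover-free.

\subsection{On the number of points}

The statement on linear independence is sharp for every $r$. The rows and the columns of a $q\times q$ grid form a linear family of $q$-sets on $q^2$ points, and the sum of the rows equals the sum of the columns.

The choice of the field also matters. The stars of the complete graph $K_{q+1}$ form a linear family of $q$-sets on only $\binom{q+1}2$ points, and their sum is zero modulo $2$.

For the number of members, the classical constructions~\cite{KS64,EFF85} now give matching bounds.

\begin{corollary}\label{cor:T}
If $r+1$ is a prime power, then $T(r)=(r+1)^2$. In general, $T(r)=(1+o(1))r^2$.
\end{corollary}

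\begin{proof}
The lower bound is Theorem~\ref{thm:main}. If $q$ is a prime power, take the $q^2+q$ lines of the affine plane of order $q$. In general, let $p$ be the least prime larger than $q$, so that $p=(1+o(1))q$, and fix a $q$-subset $I$ of $\mathbb F_p$. The graphs of the affine functions from $I$ to $\mathbb F_p$ form a linear family of $p^2$ sets of size $q$ on $pq<p^2$ points. Hence $T(r)\leq pq$.
\end{proof}

\subsection{On the extremal families}

The strict inequality in Lemma~\ref{lem:harmonic} shows that every extremal family is a partial affine plane.

\begin{proposition}\label{prop:equality}
Let $\F$ be an $r$-cover-free family on $q^2$ points with $|\F|>q^2$. Then $\F$ is a linear family of $q$-sets.
\end{proposition}

\begin{proof}
The incidence vectors are linearly dependent, so we may use the notation from the proof of Lemma~\ref{lem:dependence}. Let $\rho$ refer to covers by members of $\NN$. By Lemma~\ref{lem:harmonic}, every $A\in\PP$ satisfies $h(A,\mu)\geq\rho(A)^2\geq q^2$. As $t=q^2$, equality holds throughout~\eqref{eq:identity}. Thus $a=b$, the function $f$ is positive at every point, and $h(A,\mu)=\rho(A)^2=q^2$ for all $A\in\PP$. By Lemma~\ref{lem:harmonic} again, $|A|=q$ for all $A\in\PP$.

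By~\eqref{eq:f}, every point lies in at least two members. So each member $D$ can be covered by at most $|D|$ others, and by at most $|D|-1$ others if it shares two points with another member. Hence every member has at least $q$ points, and a member with exactly $q$ points meets every other member in at most one point. It remains to show that $|D|\leq q$ for $D\in\F\setminus\PP$.

For $A\in\PP$ we have $\sum_{x\in A}p(x)=\E|A\cap B|\leq1$ and $\sum_{x\in A}1/p(x)=|A|^2$. By the equality case of the Cauchy--Schwarz inequality, $p(x)=1/q$ for all $x\in A$. Since $\PP$ covers all the points, $f$ is constant and equal to $a/q$. For $D\in\F\setminus\PP$ we conclude that
$$
|D|\,\frac aq=\sum_{x\in D}f(x)=\sum_{A\in\PP}a_A\,|A\cap D|\leq a\;.\qedhere
$$
\end{proof}

\section{Consequences for identification}\label{sec:consequences}

\subsection{Watching systems}

In a \emph{watching system}~\cite{ACHL13}, each watcher is placed on a vertex $v$ and observes a chosen subset of $N[v]$. A set $S$ of vertices alerts the watchers that observe at least one of its elements. Let $w_\ell(G)$ be the least number of watchers in a system where distinct sets of at most $\ell$ vertices alert distinct sets of watchers. Giving each vertex a private watcher shows that $w_\ell(G)\leq n$ if $G$ has $n$ vertices.

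As noted in~\cite{FPS} for $\ell=1$, an $\ell$-identifying code of a spanning subgraph of $G$ defines such a system in $G$. The lower bounds below therefore hold for $\ell$-identifying codes too, after any number of edge deletions or additions.

\begin{corollary}\label{cor:watching}
Let $\ell\geq2$ and let $G$ be a graph on $n$ vertices.
\begin{itemize}
\item[(i)] We have $w_\ell(G)\geq\min\{n,\ell^2\}$.
\item[(ii)] If $n>T(\ell)$, then $w_\ell(K_n)<n$. Hence the least order of a graph that needs fewer watchers than vertices is $(1+o(1))\ell^2$.
\item[(iii)] As $\ell$ and $\log n/\log\ell$ tend to infinity,
$$
w_\ell(G)\geq\left(\frac{10}7-o(1)\right)\frac{\ell^2\log n}{\log\ell}\;.
$$
\end{itemize}
\end{corollary}

\begin{proof}
Put $t=w_\ell(G)$ and $r=\ell-1$. As in Observation~\ref{obs:link}, the sets of watchers alerted by single vertices form an $r$-cover-free family with $n$ members on $t$ points. If $t<n$, then Theorem~\ref{thm:main} gives $t\geq\ell^2$. This proves (i).

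For (ii), take an $\ell$-cover-free family with $T(\ell)+1$ members on $T(\ell)$ points. Add singletons on new points until there are $n$ members on $n-1$ points. Distinct subfamilies of size at most $\ell$ have distinct unions. Regard the members as the vertices of $K_n$ and the points as watchers, which gives $w_\ell(K_n)\leq n-1$. The second assertion follows from (i) and Corollary~\ref{cor:T}.

For (iii), we may assume that $t\leq\ell^2\log n$, so that $\log t=o(\log n)$. Taking logarithms in Theorem~\ref{thm:rate} gives $(1-o(1))\log n\leq(1+0.7\,t/r^2)\log(Kr)$, and the bound follows.
\end{proof}

Disjoint unions of cliques are the extremal examples in~\cite{FPS}. Applying (i) to each component, we see that a disjoint union of cliques of order $\delta+1\leq\ell^2$ needs as many watchers as vertices. So a minimum degree condition that guarantees any saving at all for $\ell$ faults must require $\delta\geq\ell^2$.

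\subsection{The order of graphs that admit a code}

Lemma~\ref{lem:harmonic} also restricts the graphs in which an $\ell$-identifying code exists.

\begin{corollary}
Let $\ell\geq2$. If a graph with $n\geq2$ vertices and no isolated vertex admits an $\ell$-identifying code, then $n\geq\ell^2-\ell+2$.
\end{corollary}

\begin{proof}
The whole vertex set is also a code, so the closed neighborhoods form an $(\ell-1)$-cover-free family. The set $N[v]$ is covered by the closed neighborhoods of the neighbors of $v$. Hence every degree $d(v)$ is at least $\ell$.

Apply Lemma~\ref{lem:harmonic} to $N[v]$, with the uniform distribution on the other $n-1$ closed neighborhoods. This gives $\ell^2\leq\sum_{x\in N[v]}(n-1)/d(x)$. Summing over $v$, we obtain
$$
n\ell^2\leq(n-1)\sum_x\frac{d(x)+1}{d(x)}\leq n(n-1)\,\frac{\ell+1}\ell\;.
$$
Therefore $n\geq1+\ell^3/(\ell+1)>\ell^2-\ell+1$.
\end{proof}

\section{Concluding remarks and open questions}

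\textbf{1.} Theorem~\ref{thm:rate} improves the constant in~\eqref{eq:DR}, but not the order of magnitude. Random constructions use $O(r^2\log n)$ points, and we do not know whether the factor $\log r$ between the two bounds can be removed. We have no reason to believe that $0.7$ is the best constant our method can give.
\vspace{0.3cm}

\textbf{2.} Lemma~\ref{lem:harmonic} holds for arbitrary covering problems. For example, let $\mu$ be the distribution on independent sets given by an optimal fractional coloring of an $n$-vertex graph $G$. Then $p(x)\geq1/\chi_f(G)$ for every vertex $x$, and so $\chi(G)^2\leq n\,\chi_f(G)$.
\vspace{0.3cm}

\textbf{3.} By Theorem~\ref{thm:main} and Proposition~\ref{prop:equality}, the equality $T(q-1)=q^2$ holds exactly when there is a linear family of more than $q^2$ sets of size $q$ on $q^2$ points. An affine plane has $q^2+q$ such sets, which suggests the following question.

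\begin{question}
Does $T(q-1)=q^2$ imply that an affine plane of order $q$ exists?
\end{question}

\end{document}
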